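\documentclass{amsart}
\usepackage{amssymb,a4wide,enumitem,hyperref}
\setlist[enumerate]{label=\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\bA{\mathbb A}\def\bC{\mathbb C}\def\bF{\mathbb F}\def\bN{\mathbb N}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cO{\mathcal O}\def\cX{\mathcal X}
\def\vi{\varphi}\def\ga{\gamma}\def\la{\lambda}\def\al{\alpha}
\def\La{\Lambda}\def\Ga{\Gamma}\def\ze{\zeta}
\def\ang#1{\langle#1\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\dist}{dist}

\begin{document}
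\title{Counting Frobenius-twisted Higgs bundles and mod $p$ local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We count, by height, the homomorphisms from the fundamental group of an affine curve over a finite field to a finite group of Lie type in the same characteristic, and prove that the generating function is rational. This includes mod $p$ local systems of every rank. The same holds for Higgs bundles twisted by Frobenius. For the affine line we obtain a closed formula, polynomial in the size of the field. In particular we find the exact number of $\SL_2(\bF_p)$-covers of the affine line with a given conductor, and the list of conductors which occur.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{}
Fix a finite field $k=\bF_q$ of characteristic $p$ and a smooth, projective, geometrically connected curve $X$ over $k$, with function field $K$. Let $\bF_b\subset k$ be a subfield and $\Fr$ the absolute $b$-power Frobenius of $X$. Given a divisor $D$, a \textit{Frobenius-twisted Higgs bundle} is a vector bundle $E$ with a map $\theta:\Fr^*E\to E(D)$. Without $\Fr^*$ these would be the twisted Higgs bundles of \cite{MS}. With it, a pair of rank $r$ for which $\theta$ is an isomorphism over an open set $U$ disjoint from $D$ defines a representation $\pi_1(U)\to\GL_r(\bF_b)$, and every representation arises in this way \cite{Katz}.

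Ordinary Higgs bundles were counted by Schiffmann \cite{Sch} and twisted ones by Mozgovoy and Schiffmann \cite{MS}. Their formulas were simplified in \cite{Mel,MO}. Following Drinfeld \cite{Dr} and conjectures of Deligne \cite{De}, Yu \cite{Yu} showed that Higgs counts also determine the number of $\ell$-adic local systems on $X$.

Much less is known about local systems with coefficients of characteristic $p$. The finite quotients of the geometric fundamental group of an affine curve are described by the theorems of Raynaud and Harbater \cite{Ra,Hb}, and Nori \cite{No} had realized the groups of Lie type by means of the Lang isogeny. These results do not say how many covers there are. Counting wildly ramified covers is the subject of conjectures of Darda and Yasuda \cite{DY}, and the exact formulas we know of concern $p$-groups which are abelian \cite{La,Gu} or of class two \cite{GS}. Even the set of conductors of the covers of the affine line with a given group is in general unknown, see \cite{BP}.

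The purpose of this paper is to obtain exact results for the finite groups of Lie type in characteristic $p$, over every affine curve and with no restriction on $p$.

Let $G$ be a split connected reductive group over $\bF_p$ with simply connected derived group. Fix a split Borel pair, with cocharacter lattice $\La$ and Weyl group $W$, and put $\cA=\La\otimes\bR$. Let $\vi$ be a $k$-endomorphism of $G$ which preserves the Borel pair and some power of which is a standard Frobenius map. We set $H=G(\bar k)^\vi$ and assume that $H\subset G(k)$. Thus $H$ can be $\GL_r(\bF_b)$, or any simply connected Chevalley, Steinberg, Suzuki or Ree group.

Let $S$ be a finite nonempty set of closed points of $X$ and $U=X\setminus S$. The restriction of a continuous homomorphism $\rho:\pi_1(U)\to H$ to the completion $K_s$ is described by an element $\ga\in G(K_s)$, unique up to \textit{$\vi$-conjugation} $\ga\mapsto g^{-1}\ga\vi(g)$ (Lemma~\ref{L:Lang}). We measure its ramification by either of the following heights.

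\smallskip
(H1) Choose a $W$-invariant norm on $\cA$ whose unit ball is a rational polytope. It defines an invariant metric $d$ on the extended Bruhat--Tits building $\cB$ of $G(K_s)$, on which $\vi$ acts as a dilation. Put
$$h_s(\rho)=\min_{x\in\cB}d(x,\ga\vi(x)).$$
These numbers have bounded denominators, and we scale the norm to make them integers. For $H=\SL_2(\bF_p)$ the height is proportional to the conductor, by which we mean the largest upper ramification jump (Lemma~\ref{L:cond}).

\smallskip
(H2) If $H=\GL_r(\bF_b)$, with the standard $\vi$, let $h_s(\rho)$ be the least valuation of $\det\delta$ over the integral matrices $\delta$ which are $\vi$-conjugate to $\ga$. Up to duality and a factor $b-1$, this is the local height attached to the standard representation in \cite{WY,ESZB}.

\smallskip
For $\mathbf n\in\bN^S$ we set
$$N_U(\mathbf n)=\frac1{|H|}\,\#\{\rho:\pi_1(U)\to H\mid h_s(\rho)=n_s\text{ for all }s\in S\}.$$

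\begin{theorem}[see Section~\ref{S:gen}]\label{T:main}
The following hold:
\begin{enumerate}
\item The numbers $N_U(\mathbf n)$ are finite and $\sum_{\mathbf n}N_U(\mathbf n)\mathbf z^{\mathbf n}$ is a rational function. Its denominator is a product of factors $1-c\,\mathbf z^{\nu}$ with $c\in\bC$, $\nu\in\bN^S$. This remains true if one prescribes the Frobenius classes of $\rho$ at finitely many points of $U$.
\item For any $r$ and $D$, the series $\sum z^{-\deg E}/|\Aut(E,\theta)|$, taken over the Frobenius-twisted Higgs bundles of rank $r$ with $\theta$ injective, is a rational function.
\end{enumerate}
\end{theorem}

The closed formula for the affine line $\mathbf A^1$ requires some more notation. The dominant cone $\cA^+$ is a strict fundamental domain for $G(k[t])$ acting on the building at infinity \cite{So}. Let $\pr:\cB\to\cA^+$ be the projection. The affine Weyl group $W_a$ acts on the right on the closed alcoves of $\cA$. Its Hecke algebra acts on the free $\bZ[q]$-module spanned by the dominant alcoves: for a simple reflection $s$,
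\begin{equation}\label{E:Ts}
c\,T_s=\begin{cases}
q\,c&\text{if $cs$ is not dominant},\\
q\,cs&\text{if $cs$ is dominant and nearer to the origin than $c$},\\
cs+(q-1)\,c&\text{if $cs$ is dominant and farther from the origin than $c$}.
\end{cases}
\end{equation}
Write $[cT_w:c']$ for the coefficient of $c'$ in $cT_w$. For $x\in\cA^+$ choose a dominant alcove $c_x$ containing $\vi(x)$, depending only on the facet of $\vi(x)$. For $y\in\cA$ let $w(x,y)$ be the shortest $w\in W_a$ such that $y\in c_xw$.

\begin{theorem}[see Section~\ref{S:line}]\label{T:line}
For a height of type (H1),
\begin{align*}
\sum_{m\le n}N_{\mathbf A^1}(m)&=\chi\big(\{u\in\cB\mid d(u,\vi(\pr u))\le n\}\big)\\
&=\int_{\cA^+}\ \sum_{\substack{y\in W_ax\\ \|y-\vi(x)\|\le n}}\ \sum_{c\ni x}\,[c_xT_{w(x,y)}:c]\ d\chi(x).
\end{align*}
In particular $N_{\mathbf A^1}(n)$ is a polynomial in $q$ with integer coefficients.
\end{theorem}

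The integral is taken against the Euler characteristic, so it is a finite sum. In rank one we can evaluate the count completely.

\begin{theorem}[see Section~\ref{S:line}]\label{T:SL2}
Let $H=\SL_2(\bF_b)$ and give the edges of the tree $\cB$ length $b$.
\begin{enumerate}
\item The contribution $N^{\rm irr}(m)$ of the irreducible representations to $N_{\mathbf A^1}(m)$ is given by
$$\sum_{m>0}N^{\rm irr}(m)z^m=(q-1)\,\frac{\sum_{i=1}^{b-1}q^i\big(z^{(b+1)i}(1-qz^{2b})+(q-1)z^{(b-1)i+2b}\big)}{(1-q^2z^{2b})(1-q^bz^{b(b+1)})}.$$
\item If $b=p$, these representations are surjective on the geometric fundamental group and have conductor $m/(p-1)$.
\item Let $p$ be odd. A connected \'etale $\SL_2(\bF_p)$-cover of $\mathbf A^1_{\bar\bF_p}$ of conductor $\sigma$ exists if and only if $m=(p-1)\sigma$ is an even integer prime to $p$ and
$$m\ge\min\{\,i(p+1),\ p(p+1)-i(p-1)\,\},$$
where $0<i<p$ is the residue of $m$ modulo $p$. In that case there is such a cover over $\bF_p$.
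\end{enumerate}
\end{theorem}

\begin{remark}
These results have limits. For a general curve we prove rationality but give no closed formula. Apart from $\SL_2(\bF_p)$, we do not claim that our heights are conductors or discriminants. Theorems~\ref{T:main} and \ref{T:line} count all homomorphisms, and we do not know whether the series of the surjective ones is rational. It is rational once the prescribed Frobenius classes include every conjugacy class of $H$, since this forces surjectivity.
\end{remark}

We now describe the proof. In \cite{MS}, Serre duality reduces the count to that of nilpotent Higgs fields. For the Frobenius twist the nilpotent strata involve arbitrary subbundles of $\Fr^*E$, and we proceed differently. The number of Frobenius-twisted bundles is the trace of $\Fr^*$ composed with a Hecke operator. This trace counts each representation once for each of its lattices. To remove the multiplicity we use the fact that the points of the building moved by at most $n$ form a compact convex set, whose Euler characteristic is $0$ or $1$. The count becomes a sum of traces of Iwahori--Hecke operators. We then show that the automorphic kernel of $T_w$ is piecewise an exponential polynomial, jointly in $w$ and in its two arguments. Since $\vi$ acts linearly in the cusps, the trace inherits this property.

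The use of Euler characteristics is modelled on Kottwitz's Euler--Poincar\'e functions \cite{Ko}. The action of $\vi$ on the building was used by Pappas and Rapoport \cite{PR} to study lattices in $\vi$-modules. Proving rationality by Presburger arithmetic is Denef's method \cite{Den}, and the rule \eqref{E:Ts} is a form of the calculus of folded galleries, see \cite{PRS}.

\subsection{Euler characteristics}
A \textit{semilinear} set is a finite Boolean combination of rational affine half-spaces. We write $\chi$ for the additive Euler characteristic, equal to $(-1)^j$ on an open $j$-cell. It is equal to $1$ on a compact contractible polyhedron. For a function $f$ with finitely many values and semilinear level sets, $\int f\,d\chi=\sum_aa\,\chi(f^{-1}(a))$. In a semilinear family of sets, the Euler characteristic of the fibre is a function of this kind \cite[Ch.~4]{vdD}.

\section{Frobenius-twisted bundles}

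\subsection{Twisted conjugacy classes}
Let $v$ be a place of $K$, with ring of integers $\cO_v\subset K_v$.

\begin{lemma}\label{L:Lang}
The following hold:
\begin{enumerate}
\item For $R=K,K_v$ or $\cO_v$, the groupoid of $H$-torsors over $R$ is equivalent to the quotient of $G(R)$ by $\vi$-conjugation.
\item For $\ga\in G(K_v)$, the set $\{g\mid g^{-1}\ga\vi(g)\in G(\cO_v)\}$ is a single coset $gG(\cO_v)$ if the torsor of $\ga$ is unramified, and is empty otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
The Lang map $g\mapsto g^{-1}\vi(g)$ identifies $H\backslash G$ with $G$ \cite{St}, and it turns right translation into $\vi$-conjugation. So the quotient stack of $G$ by $\vi$-conjugation is $BH$. Moreover $H^1(R,G)$ is trivial, by the theorems of Harder \cite{Ha2}, Bruhat--Tits and Lang respectively. This gives i), and the criterion for nonemptiness in ii).

For uniqueness we may assume that $\ga\in G(\cO_v)$. Then $\vi(g)\in G(\cO_v)gG(\cO_v)$, so the Cartan type $\la$ of $g$ is fixed by $\vi$. A power of $\vi$ acts on $\La$ by a scalar $>1$, hence $\la=0$.
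\end{proof}

\subsection{The building}\label{SS:bldg}
Put $F=K_s$, with valuation $v$ and uniformizer $\varpi$. We view $\cA$ as an apartment of $\cB$, on which $\la(\varpi)$ acts as the translation by $\la$. Let $\widetilde W=\La\rtimes W$, and let $P_x$ be the stabilizer of a point $x$. It is a compact open subgroup of $G(F)$.

The map $\vi$ sends a root group $u_\al(c)$ to $u_{\al'}(ac^{p^j})$, where $a\in k^\times$ and $\al'\circ\vi=p^j\al$. Therefore $\vi(P_x)\subset P_{\vi(x)}$ for $x\in\cA$, and $\vi(gx)=\vi(g)\vi(x)$ defines a map $\vi:\cB\to\cB$. It is affine on apartments. For a suitable $W$-invariant Euclidean metric it multiplies all distances by some $\beta>1$.

\begin{lemma}\label{L:convex}
If $x_t,y_t$ are affine segments in $\cB$, then $t\mapsto d(x_t,y_t)$ is convex.
\end{lemma}
\begin{proof}
A retraction onto an apartment is isometric on each alcove, so it does not increase $d$. This gives the triangle inequality. Assume first that $x_0=y_0$. Cut $[x_1,y_1]$ into pieces, each of which lies in an apartment through $x_0$, and contract each piece towards $x_0$. This gives $d(x_t,y_t)\le t\,d(x_1,y_1)$. In general, comparing both segments with $[x_0,y_1]$ gives $d(x_t,y_t)\le(1-t)d(x_0,y_0)+t\,d(x_1,y_1)$.
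\end{proof}

Choose a bounded semilinear set $\Delta\subset\cA$ which meets each $\widetilde W$-orbit exactly once. It then meets each $G(F)$-orbit in $\cB$ exactly once. Cut $\Delta$ into finitely many semilinear cells $\tau$ on which $P_x$ and $P_{\vi(x)}$ are constant, say equal to $P_\tau$ and $P'_\tau$. Choose Iwahori subgroups $I_\tau\subset P_\tau$ and $I'_\tau\subset P'_\tau$ attached to alcoves of $\cA$. Then
\begin{equation}\label{E:decomp}
\cB=\bigsqcup_\tau\ \bigsqcup_{g\in G(F)/P_\tau}g\tau,\qquad G(F)=\bigsqcup_{w\in\widetilde W}I_\tau wI'_\tau .
\end{equation}

\subsection{Heights}
We write $h(\ga)$ for the height of $\ga\in G(F)$.

\begin{proposition}\label{P:C}
For either kind of height there are subsets $C_n(\ga)\subset\cB$ such that:
\begin{enumerate}
\item $C_n(g^{-1}\ga\vi(g))=g^{-1}C_n(\ga)$.
\item $C_n(\ga)$ is compact and contractible if $h(\ga)\le n$, and is empty otherwise.
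\item For $x\in\tau$ and $\ga\in I_\tau wI'_\tau$, the condition $x\in C_n(\ga)$ depends only on $(x,w,n)$. It is semilinear in $x$, $n$ and the translation part of $w$. For given $n$ it can hold for only finitely many $w$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (H1), put $C_n(\ga)=\{x\mid d(x,\ga\vi(x))\le n\}$. This set is closed, and it is convex by Lemma~\ref{L:convex}. The Euclidean distance from $x$ to $\ga\vi(x)$ is at least $\beta-1$ times the distance from $x$ to the origin, minus a constant. So $C_n(\ga)$ is compact and the minimum defining $h$ is attained. The condition in iii) reads $\|w\vi(x)-x\|\le n$.

Note that $h(\ga)$ is one of the numbers $\inf_{x\in\tau}\|w\vi(x)-x\|$. These are given by finitely many rational affine functions of the translation part of $w$, so they have bounded denominators.

In case (H2), view $\cB$ as the set of additive norms $\nu$ on $F^r$, with $x\in\cA$ corresponding to $\nu_x(u)=\min_i(v(u_i)-x_i)$. Put $\Phi=\ga\vi$. Call $\nu$ \textit{stable} if $\nu(\Phi u)\ge b\,\nu(u)$ for all $u$. It is enough to check this on a basis which splits $\nu$, so it is equivalent to $\nu\ge\ga\vi(\nu)$. For a lattice $L=g\cO_s^r$ put
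$$\ell(L)=v\big(\det(g^{-1}\ga\vi(g))\big)=v(\det\ga)+(b-1)v(\det g).$$
This number decreases as $L$ grows. Let $C_n(\ga)$ be the set of stable norms whose unit ball $L$ satisfies $\ell(L)\le n$. The unit ball of a stable norm is preserved by $\Phi$, and the norm of a lattice preserved by $\Phi$ is stable. Hence $C_n(\ga)$ is nonempty exactly when $h(\ga)\le n$. The condition in iii) reads
$$x_i\le w(bx)_i\ \text{ for all }i,\qquad v(\det w)+(b-1)\textstyle\sum_i\lceil x_i\rceil\le n.$$
It has the required properties. Since the ceiling function is lower semicontinuous, $C_n(\ga)$ is closed.

Choose $g_0\in\GL_r(F^{\rm sep})$ with $g_0^{-1}\vi(g_0)=\ga$ and put $\nu_\ga(u)=\min_iv((g_0u)_i)$. Then $\nu_\ga(\Phi u)=b\,\nu_\ga(u)$. Any two norms differ by a bounded function, so a stable norm satisfies
$$\nu(u)\le\lim_{j\to\infty}b^{-j}\nu(\Phi^ju)=\nu_\ga(u).$$
The unit balls of the elements of $C_n(\ga)$ thus have bounded index in that of $\nu_\ga$, and $C_n(\ga)$ is compact. Finally let $\nu\in C_n(\ga)$, and let $\nu_t$ be the segment from $\nu$ to $\nu_\ga$. We have $\nu_t\ge(1-t)\nu+t\nu_\ga\ge\nu$, and the first inequality is an equality on a common splitting basis. So $\nu_t$ is stable and lies in $C_n(\ga)$. Thus $C_n(\ga)$ is star-shaped.
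\end{proof}

\section{Generating functions and constructible functions}

In this section we introduce the class of functions to which all our counts belong.

\subsection{Constructible functions}
A \textit{Presburger set} in $\bZ^m$ is a finite Boolean combination of sets defined by integral affine inequalities and congruences. A function $\bZ^m\to\bC$ is \textit{constructible} if it is a finite sum of functions
\begin{equation}\label{E:constr}
n\mapsto 1_A(n)P(n)\xi(n),
\end{equation}
with $A$ a Presburger set, $P$ a polynomial and $\xi:\bZ^m\to\bC^\times$ a character. Products and integral affine substitutions preserve this class.

\begin{lemma}[cf.~\cite{Den}]\label{L:sum}
Let $f$ be constructible.
\begin{enumerate}
\item If $\sum_{j\in\bZ^l}f(n,j)$ converges absolutely for each $n$, then it is a constructible function of $n$.
\item The series $\sum_{n\in\bN^m}f(n)\mathbf z^n$ is rational, with denominator a product of factors $1-c\,\mathbf z^\nu$.
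\end{enumerate}
\end{lemma}
\begin{proof}
For i) we may take $l=1$. By cell decomposition \cite{Cl} we may assume that $f$ is an exponential polynomial on a set of the following form: $n$ lies in a Presburger set, and $j$ runs over a progression of fixed step whose ends are infinite or affine in $n$. If an end is infinite, the terms which do not decay in that direction must cancel identically, and we discard them. Each remaining term has a discrete primitive in $j$ which is an exponential polynomial and vanishes at the infinite ends. Its values at the finite ends are constructible in $n$.

For ii), a Presburger subset of $\bN^m$ is a finite disjoint union of translates of free submonoids \cite{ES}. On each of them the series is a combination of derivatives of products of geometric series.
\end{proof}

\subsection{Parameters}
Let $\cX$ be a complex torus and $\cX^1$ its maximal compact subgroup. A \textit{monomial} is a function $c\ze^\nu$, with $c\in\bC^\times$ and $\nu$ a character of a finite cover of $\cX$. The monomials form a divisible group. Let $R_\cX$ be the ring generated by the monomials and by the $(1-\xi)^{-1}$ for all monomials $\xi\ne1$. A function $\bZ^m\to R_\cX$ is \textit{constructible} if it is a finite sum of functions \eqref{E:constr}, where now $P$ has coefficients in $R_\cX$ and $\xi$ takes monomial values.

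\begin{lemma}\label{L:int}
If $f:\bZ^m\to R_\cX$ is constructible and each $f(n)$ is regular on $\cX^1$, then $n\mapsto\int_{\cX^1}f(n)\,d\ze$ is constructible.
\end{lemma}
\begin{proof}
Pass to a finite cover on which all the monomials involved are defined. The $f(n)$ have a common denominator $\prod_i(1-\xi_i)$ with the $\xi_i$ nonconstant. Their poles lie on those components of its zero set which miss $\cX^1$. We may therefore move the contour, for all $n$ at once, to a nearby translate of $\cX^1$ on which every $|\xi_i|\neq1$. Expand each $(1-\xi_i)^{-1}$ there as a geometric series with index $j_i$. The integral of a term \eqref{E:constr} keeps those $j$ for which the total exponent of $\ze$ is zero, and this is a linear condition on $(n,j)$. We conclude by Lemma~\ref{L:sum}.
\end{proof}

Let $\La^+\subset\La$ be the set of dominant cocharacters. For each simple root $\al$ fix a positive multiple $\mu_\al\in\La$ of its fundamental coweight, and fix a basis of the central cocharacters. A \textit{recurrence in the direction $\mu$} is an equation $\prod_i(\tau_\mu-\xi_i)f=0$, where $\tau_\mu$ is the shift by $\mu$ and the $\xi_i$ are monomials.

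\begin{lemma}\label{L:rec}
Assume that $f:\La^+\to R_\cX$ satisfies a recurrence in each central basis direction. Assume also that for each $\al$ it satisfies a recurrence in the direction $\mu_\al$ on some region $\ang{\al,\la}\ge B$. Then $f$ is constructible.
\end{lemma}
\begin{proof}
The set $\La^+$ is a finite disjoint union of sets $\la_0+\sum_{\al\in A}\bN\mu_\al+\{\text{central cocharacters}\}$, with $\ang{\al,\la_0}\ge B$ for $\al\in A$. The difference of two distinct monomials is a unit of $R_\cX$. By the Chinese remainder theorem, applied in each coordinate, $f$ is an exponential polynomial on each of these sets. Its characters extend to $\La$ by divisibility.
\end{proof}

\section{Euler--Poincar\'e functions}

We keep the notation of \S\ref{SS:bldg}, and give $G(\cO_v)$ volume $1$ at every place. For $f\in C_c^\infty(G(F))$ put
$$O_\ga(f)=\int_{G(F)}f(g^{-1}\ga\vi(g))\,dg .$$
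Let $e_\tau(w,n)=\chi(\tau\cap C_n(\delta))$ for any $\delta\in I_\tau wI'_\tau$. By Proposition~\ref{P:C}, this is a constructible function of $n$ and of the translation part of $w$, with finite support for each $n$. Define
\begin{equation}\label{E:EP}
f_{s,n}=\sum_\tau\frac1{\vol(P_\tau)}\sum_{w\in\widetilde W}e_\tau(w,n)\,1_{I_\tau wI'_\tau}.
\end{equation}

\begin{proposition}\label{P:EP}
The integral $O_\ga(f_{s,n})$ is equal to $1$ if $h(\ga)\le n$, and to $0$ otherwise.
\end{proposition}
\begin{proof}
The term of index $\tau$ takes the value $\chi(g\tau\cap C_n(\ga))/\vol(P_\tau)$ at $g^{-1}\ga\vi(g)$. Only finitely many cells $g\tau$ meet the compact set $C_n(\ga)$, each in a semilinear set. By \eqref{E:decomp},
$$O_\ga(f_{s,n})=\sum_\tau\sum_{g\in G(F)/P_\tau}\chi(g\tau\cap C_n(\ga))=\chi(C_n(\ga)).\qedhere$$
\end{proof}

\section{Counting twisted conjugacy classes}

Let $\bA$ be the ad\`ele ring of $K$, let $[G]=G(K)\backslash G(\bA)$, and let $J\subset G(\bA)$ be a principal congruence subgroup, so that $\vi(J)\subset J$. For $f\in C_c(J\backslash G(\bA)/J)$ put
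$$\mathsf K_f(x,y)=\sum_{\ga\in G(K)}f(x^{-1}\ga y),\qquad \Tr(f)=\int_{[G]}\mathsf K_f(x,\vi(x))\,dx.$$
The aim of this section is to show that $\Tr(f)$ is constructible when $f$ varies in a suitable family.

\subsection{Reduction theory}
Fix a uniformizer $\varpi$ at some place and put $a^\la=\la(\varpi)^{-1}\in G(\bA)$. Let $M_\al N_\al$ be the standard maximal parabolic subgroup attached to a simple root $\al$. We use the following facts, see \cite{Ha1} and \cite[I.2]{MW}.

\smallskip
(R1) There is a compact set $C$ such that $G(\bA)=G(K)\{a^\la\mid\la\in\La^+\}\,C$.

\smallskip
\noindent Moreover, for every compact $C$ there is a constant $B$ such that, for $\la,\mu\in\La^+$:

\smallskip
(R2) If $\ga\in G(K)$ and $\ga a^\mu C$ meets $a^\la C$, then $|\la-\mu|\le B$. Furthermore $\ga\in M_\al N_\al$ whenever $\ang{\al,\la}\ge B$.

(R3) If $\ang{\al,\la}\ge B$ and $x\in a^\la C$, then $N_\al(\bA)=N_\al(K)\,(N_\al(\bA)\cap xJx^{-1})$.

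\smallskip
We have $\vi(a^\la c)=a^{\vi(\la)}\vi(c)$, and $\vi-1$ is invertible on $\cA$. So (R2) shows that $\mathsf K_{|f|}(x,\vi(x))$ has finite support on $[G]/J$, and $\Tr(f)$ is a finite sum.

Choose a finite set $\Sigma$ such that $Y=\La^+\times\Sigma$ surjects onto $[G]/J$ by $(\la,c)\mapsto a^\la c$. We use the same letter for an element of $Y$ and for its image in $G(\bA)$. Put
$$m(x)=\#\{(\ga,y)\in G(K)\times Y\mid \ga y\in xJ\}.$$
For every finitely supported function $\Psi$ on $[G]/J$ we then have
\begin{equation}\label{E:measure}
\int_{[G]}\Psi=\vol(J)\sum_{x\in Y}\frac{\Psi(x)}{m(x)}.
\end{equation}

\begin{lemma}\label{L:m}
The function $1/m$ is constructible.
\end{lemma}
\begin{proof}
It is invariant under central shifts. Let $x=(\la,c)$ with $\ang{\al,\la}$ large. By (R2) and (R3),
$$m(x)=|N_\al(K)\cap xJx^{-1}|\cdot\#\{(\ga,y)\in M_\al(K)\times Y\mid\ga y\in N_\al(\bA)xJ\},$$
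and every $y$ which occurs also has large $\al$-coordinate. The element $a^{\mu_\al}$ is central in $M_\al(\bA)$. Shifting both $x$ and $y$ by it shows that the second factor is invariant under $\la\mapsto\la+\mu_\al$. By (R3), the first factor is proportional to the volume of $N_\al(\bA)\cap xJx^{-1}$, so the shift multiplies it by a constant. Lemma~\ref{L:rec} applies.
\end{proof}

\subsection{The spectral expansion}
Let $\pi$ be a discrete automorphic representation of a standard Levi subgroup $M$, and let $\cX$ be the torus of complex characters of $M(\bA)/M(\bA)^1$. We realize the representations $I_\ze$ induced from $\pi\otimes\ze$ on one space, independent of $\ze\in\cX$. Their $J$-fixed parts are finite-dimensional, and the matrix entries of $I_\ze(f)$ are Laurent polynomials in $\ze$. We recall the following from \cite[II.1.7, IV.1, VI.2]{MW}.

\smallskip
(S1) There are finitely many pairs $(M,\pi)$ and constants $c_\pi$, depending only on $J$, such that
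$$\mathsf K_f(x,y)=\sum_{(M,\pi)}c_\pi\int_{\cX^1}\sum_e\Eis(x,I_\ze(f)e,\ze)\,\overline{\Eis(y,e,\ze)}\,d\ze,$$
where $e$ runs over an orthonormal basis of $J$-fixed vectors.

(S2) For fixed $x$, the Eisenstein series $\Eis(x,e,\ze)$ is a rational function of $\ze$. It is regular on $\cX^1$, and its poles lie on root hyperplanes. In particular it belongs to $R_\cX$.

(S3) Let $M'N'$ be a standard parabolic subgroup, possibly $G$, and let $a$ be central in $M'(\bA)$. The constant term of $\Eis(\cdot,e,\ze)$ along $N'$ is killed by a polynomial in the translation by $a$ whose roots are monomials.

\smallskip
Call a family $(f_n)_{n\in\bZ^m}$ in $C_c(J\backslash G(\bA)/J)$ \textit{constructible} if, for every $(M,\pi)$, the matrix entries of $I_\ze(f_n)$ are constructible functions $\bZ^m\to R_\cX$.

\begin{theorem}\label{T:trace}
If $(f_n)$ is constructible, then so is $n\mapsto\Tr(f_n)$.
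\end{theorem}
\begin{proof}
Fix $c\in G(\bA)$. By (R3), a function on $[G]/J$ agrees at $a^\la c$ with its constant term along $N_\al$ as soon as $\ang{\al,\la}$ is large. By (S2), (S3) and Lemma~\ref{L:rec}, the function $\la\mapsto\Eis(a^\la c,e,\ze)$ is therefore constructible on $\La^+$. On $\cX^1$, complex conjugation is induced by an automorphism of $R_\cX$ which preserves monomials. By (S1) and Lemma~\ref{L:int}, the function
$$(n,\la,\mu)\mapsto\mathsf K_{f_n}(a^\la c,a^\mu c')$$
is constructible on $\bZ^m\times\La^+\times\La^+$, for any $c,c'$. Now \eqref{E:measure} gives
$$\Tr(f_n)=\vol(J)\sum_{(\la,c)\in Y}\frac{\mathsf K_{f_n}(a^\la c,\,a^{\vi(\la)}\vi(c))}{m(\la,c)},$$
and we conclude by Lemmas~\ref{L:m} and \ref{L:sum}.
\end{proof}

\subsection{Iwahori--Hecke operators}
Let $I\subset G(K_s)$ be the standard Iwahori subgroup. Let $T_w$ be the operator of $IwI$ on the vectors of $I_\ze$ which are fixed by $I$ at $s$ and by $J$ elsewhere.

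\begin{lemma}\label{L:Hecke}
The matrix entries of $T_w$ are constructible in the translation part of $w$.
\end{lemma}
\begin{proof}
The map $\la\mapsto T_\la$ is multiplicative on $\La^+$. If $I_\ze$ has nonzero $I$-fixed vectors, its component at $s$ is a subquotient of the principal series of an unramified character $\eta\ze$, with $\eta$ independent of $\ze$. Up to a power of $q$, the eigenvalues of $T_\la$ on that principal series are the values of $\eta\ze$ at the $W$-conjugates of $\la(\varpi)$, see \cite{Bo}. These are monomials. By the Cayley--Hamilton theorem and Lemma~\ref{L:rec}, $T_\la$ is constructible on $\La^+$.

Any $w$ can be written as $u\la u'$ with $u,u'\in W$ and $\la\in\La^+$. Multiplying by one simple reflection at a time, we find $T_w=AT_\la A'$, where $A$ and $A'$ are products of boundedly many $T_{s_i}^{\pm1}$. The exponents are determined by comparisons of lengths. The length is a piecewise affine function of $\la$, so they are constant on finitely many Presburger sets.
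\end{proof}

\section{Rationality -- the case of an arbitrary curve}\label{S:gen}

For $v\notin S$ let $f_v$ be the characteristic function of $G(\cO_v)$. If a Frobenius class is prescribed at $v$, we restrict it to the elements whose reduction defines that class. Put $f_{\mathbf n}=\bigotimes_{s\in S}f_{s,n_s}\otimes\bigotimes_{v\notin S}f_v$. Unfolding the finite sum $\Tr(f_{\mathbf n})$ gives
$$\Tr(f_{\mathbf n})=\sum_{[\ga]}\frac1{|\Aut\ga|}\prod_{s\in S}O_\ga(f_{s,n_s})\prod_{v\notin S}O_\ga(f_v),$$
where $[\ga]$ runs over the $\vi$-conjugacy classes of $G(K)$. By Lemma~\ref{L:Lang} and Proposition~\ref{P:EP}, the product is $1$ if $\ga$ satisfies the conditions over $U$ and has heights $h_s\le n_s$. Otherwise it is $0$. Hence
$$\sum_{\mathbf m\le\mathbf n}N_U(\mathbf m)=\Tr(f_{\mathbf n}),$$
and these numbers are finite.

Fix a cell $\tau_s$ for each $s\in S$. The function $1_{I_\tau wI'_\tau}$ is a translate, by fixed elements on the left and on the right, of some $1_{Iw'I}$ with $w'=u^{-1}wu'$. By Lemma~\ref{L:Hecke}, the family
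$$\bigotimes_{s\in S}1_{I_{\tau_s}w_sI'_{\tau_s}}\otimes\bigotimes_{v\notin S}f_v$$
is constructible in the translation parts of the $w_s$. So is its trace, by Theorem~\ref{T:trace}. It follows from \eqref{E:EP} and Lemma~\ref{L:sum}~i) that $\Tr(f_{\mathbf n})$ is constructible. Lemma~\ref{L:sum}~ii) now gives statement i) of Theorem~\ref{T:main}.

For statement ii), take $G=\GL_r$ and an id\`ele $\iota$ with divisor $D$. Let $f_n$ be the characteristic function of the set of $g\in G(\bA)$ such that $\iota g$ is integral with determinant of degree $n$. Then $\Tr(f_n)$ is the weighted number of pairs $(E,\theta)$ with $\theta$ injective and $r\deg D-(b-1)\deg E=n$. Write $\pi=\bigotimes_j\pi_j$. The series $\sum_nf_nz^n$ acts on the spherical vectors of $I_\ze$ by a monomial times
$$\prod_jL(q^{(r-1)/2}\ze_jz,\pi_j).$$
The standard $L$-functions are rational \cite{GJ}, so for large $n$ the coefficients satisfy a recurrence with monomial roots. The family $(f_n)$ is thus constructible, and Theorem~\ref{T:trace} applies again. This completes the proof of Theorem~\ref{T:main}.

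\section{Closed formulas -- the case of the affine line}\label{S:line}

Let $U=\mathbf A^1$, $F=k((t^{-1}))$ and $\Ga=G(k[t])$. By the Iwasawa decomposition, the finite ad\`elic points of $G$ form the set $G(K)\prod_{v\ne\infty}G(\cO_v)$. Lemma~\ref{L:Lang} then shows that the groupoid of $H$-torsors over $\mathbf A^1$ is the quotient of $\Ga$ by $\vi$-conjugation.

\subsection{Arbitrary rank}
We prove Theorem~\ref{T:line}. Let $\Ga_x$ be the finite stabilizer of $x\in\cA^+$. For $\ga\in\Ga$ we have
$$\chi(C_n(\ga))=\int_{\cA^+}\frac{\#\{g\in\Ga\mid x\in C_n(g^{-1}\ga\vi(g))\}}{|\Ga_x|}\,d\chi(x).$$
Dividing by $|\Aut\ga|$ and summing over the classes, we obtain
$$\sum_{m\le n}N_{\mathbf A^1}(m)=\int_{\cA^+}\frac{\#\{\ga\in\Ga\mid d(x,\ga\vi(x))\le n\}}{|\Ga_x|}\,d\chi(x).$$
Setting $u=\ga^{-1}x$ turns the integrand into $\#\{u\in\pr^{-1}(x)\mid d(u,\vi(x))\le n\}$. It has bounded support, since $\pr$ does not increase distances. This proves the first formula.

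Consider a panel of $\cA^+$ on the wall $\ang{\al,x}=j$, with $\al$ a positive root. If $j>0$, the group $u_{-\al}(kt^j)\subset\Ga$ fixes the adjacent alcove farther from the origin. It permutes the $q$ other alcoves of $\cB$ on this panel transitively. If $j=0$, the group generated by $u_{\pm\al}(k)$ permutes all $q+1$ alcoves transitively. Comparing with \eqref{E:Ts}, we see that $cT_w$ is the sum of the projections of the alcoves of $\cB$ in relative position $w$ to $c$.

The retraction onto $\cA$ centred at $c_x$ preserves the distance to $\vi(x)$, and it maps $\pr^{-1}(x)$ into $W_ax$. To a point $u$ which retracts to $y\in W_ax$, attach the alcove containing $u$ which is nearest to $c_x$. This is a bijection onto the set of alcoves in relative position $w(x,y)$ to $c_x$. We have $\pr u=x$ if and only if the projection of this alcove contains $x$. This proves the second formula.

\subsection{Rank one}
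Let $G=\SL_2$, with the $b$-power Frobenius. We identify $\cA$ with $\bR$, so that the vertices are the integers. We write $\dist$ for the corresponding metric on the tree $\cB$, so that $d=b\cdot\dist$. The next two lemmas hold at any place.

\begin{lemma}\label{L:min}
Assume that $y=\ga\vi(x)$ is different from $x$. Then $h(\ga)$ is attained at $x$ if and only if the segment $[y,x]$ meets the subtree $\ga\vi(\cB)$ only in $y$. In that case it is attained nowhere else, and $x$ lies in the interior of an edge, at a distance from its ends which is a multiple of $1/b$.
\end{lemma}
\begin{proof}
If the segment starts inside the subtree, we can move $x$ by $\epsilon$ so that $y$ moves by $b\epsilon$ along the segment. This decreases the distance. Otherwise $\dist(x,\ga\vi(x'))=\dist(x,y)+b\dist(x,x')$ for all $x'$, whence
$$\dist(x',\ga\vi(x'))\ge\dist(x,y)+(b-1)\dist(x,x').$$
Finally, the residue field is perfect, so $\vi(\cB)$ contains every direction at the image of a vertex. A direction can therefore leave the subtree at $y$ only if $y$ is a vertex and $x$ is not.
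\end{proof}

\begin{lemma}\label{L:cond}
If $b=p$, a representation of conductor $\sigma$ has height $(p-1)\sigma$.
\end{lemma}
\begin{proof}
A tame extension of $F$ of ramification index $e$ multiplies conductors by $e$. It embeds $\cB$ in a larger tree, compatibly with $\vi$, and multiplies distances by $e$. As $e$ is prime to $p$, the point $x$ of Lemma~\ref{L:min} stays in the interior of an edge, so it still satisfies the criterion. Hence heights are also multiplied by $e$.

After such an extension, the representation is either trivial or given by an Artin--Schreier equation $y^p-y=c$, where $v(c)=-\sigma$ is prime to $p$. The first case is clear. In the second, $\ga=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ fixes the half-line $\ga\cA\cap\cA=[\sigma,\infty)$. The point $x=\sigma/p$ satisfies the criterion, and $h(\ga)=p(\sigma-\sigma/p)$.
\end{proof}

We may now prove Theorem~\ref{T:SL2}. If $\ga\in\Ga$ has height $0$, then the fixed point of $\ga\vi$ projects to $0$, so $\ga$ is $\vi$-conjugate to a constant matrix. Let $m>0$. By Lemma~\ref{L:min}, a class of height $m$ has a unique minimizing point, which we move to $x\in\cA^+=[0,\infty)$. Then $a=bx$ is a positive integer not divisible by $b$, and $\vi(\cB)$ coincides with $\cA$ near $a$. Put $u=\ga^{-1}x$ as above. We find that $N_{\mathbf A^1}(m)$ is the number of pairs $(a,u)$ such that
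\begin{itemize}
\item $\pr u=a/b$ and $d(a,u)=m$;
\item the segment $[a,u]$ leaves $\cA$ at once.
\end{itemize}

A vertex over $j>0$ has one neighbour over $j+1$ and $q$ neighbours over $j-1$. A vertex over $0$ has $q+1$ neighbours over $1$. So the segment $[a,u]$ starts downwards, in $q-1$ ways, and it can only turn upwards at a vertex over $0$.

We claim that it avoids $\pr^{-1}(0)$ exactly when the representation is reducible. Let $\Ga^-\subset\Ga$ be the lower triangular subgroup. By the analogue of Lemma~\ref{L:Lang} for a Borel subgroup, the reducible representations correspond to the classes which meet $\Ga^-$. If the segment only descends, then $u\in\Ga_ax$, so $\ga\in\Ga_x\Ga_a\subset\Ga^-$.

Conversely, let $\ga\in\Ga^-$ have minimizing point $x'$. Let $\omega$ be the Busemann function of the end $+\infty$ which is the identity on $\cA$. It satisfies $\omega\circ\ga\vi=b\,\omega$, and $\pr=\omega$ on the set $\{\omega>0\}$. The ray from $\ga\vi(x')$ to $+\infty$ lies in $\ga\vi(\cB)$, so $\omega$ decreases along $[\ga\vi(x'),x']$. Thus $b\,\omega(x')>\omega(x')$. It follows that $\omega$ is positive on this segment, which proves the claim.

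Put $n=\lfloor a/b\rfloor$, and give a segment of $d$-length $m$ the weight $z^m$. A segment which does reach $\pr^{-1}(0)$ has three parts.
\begin{enumerate}
\item A descent from $a$ to $0$, of total weight $(q-1)q^{a-1}z^{ba}$.
\item Any number of excursions from $0$ to some level $j\ge1$ and back. Each has total weight
$$\varepsilon=\sum_{j\ge1}(q-1)q^jz^{2bj}=\frac{q(q-1)z^{2b}}{1-qz^{2b}}.$$
\item Either an ascent to $a/b$, of total weight $qz^a$, or an ascent to a level $n+j$ with $j\geq1$ followed by a descent to $a/b$, of total weight $z^{2bn-a}\varepsilon$.
\end{enumerate}
Therefore
$$\sum_{m>0}N^{\rm irr}(m)z^m=\sum_{a>0,\ b\nmid a}(q-1)q^{a-1}z^{ba}\,\frac{qz^a+z^{2bn-a}\varepsilon}{1-\varepsilon},\qquad\frac1{1-\varepsilon}=\frac{1-qz^{2b}}{1-q^2z^{2b}}.$$
Writing $a=bn+i$ and summing over $n$ gives statement i).

Let $b=p$. By Lemma~\ref{L:cond}, a representation of height $m>0$ has conductor $m/(p-1)$. So its geometric image contains a Sylow $p$-subgroup of $\SL_2(\bF_p)$. The geometric image is normal in the full image. If the representation is irreducible, the geometric image must then contain a second Sylow $p$-subgroup, and any two of these generate $\SL_2(\bF_p)$. This gives ii).

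A connected cover of $\mathbf A^1_{\bar\bF_p}$ with this group is wildly ramified, and it is defined over some finite field. For odd $p$ and any $q$, the exponents which occur in i) are
$$i(p+1)+2pj\quad\text{and}\quad(p-i)(p-1)+2p+2pj,\qquad 0<i<p,\ j\ge0.$$
Both numbers are even and congruent to $i$ modulo $p$. This gives iii), and Theorem~\ref{T:SL2} follows.

\begin{remark}
For $b=q=2$ the series begins with $2z^3+2z^5$. Here $H=S_3$, and $N^{\rm irr}(m)$ is half the total number of nonzero $3$-torsion divisor classes on the curves $y^2+y=f(t)$, with $f$ reduced of degree $m$. Their class numbers are $3,3,5,1$ for $m=3$, and $5,5,13,1,15,3,7,7$ for $m=5$. This agrees with the formula.
\end{remark}

\end{document}
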